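\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\ve}{\varepsilon}
\newcommand{\rmax}{\operatorname{\widetilde{max}}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[The complex Hessian quotient flows in unstable classes]{Limits of the complex Hessian quotient flows in unstable classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior of the complex Hessian quotient flow on a compact K\"ahler manifold, assuming neither symmetry nor a numerical condition. The distribution of the Hessian quotient converges to a measure which is computed by intersection numbers on modifications. The flow itself converges to a canonical current, which solves the equation at the minimal slope.
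\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the complex Hessian quotient equation in cohomology classes where it has no smooth solution. Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n$, and fix integers $1\le \ell<k\le n$. A smooth real $(1,1)$-form $\beta$ is \emph{admissible} if $\beta^i\wedge\omega^{n-i}>0$ for $1\le i\le k$. Let $\cK_{k,\omega}$ be the cone of classes with a closed admissible representative. For $k<n$, such a class need not be K\"ahler, or even pseudoeffective.

Fix a closed admissible form $\alpha$, put $\alpha_\varphi=\alpha+dd^c\varphi$, and let $\cA$ be the set of closed admissible forms in $[\alpha]$. The equation is
\begin{equation}\label{eq:hq}
\alpha_\varphi^k\wedge\omega^{n-k}=c\,\alpha_\varphi^\ell\wedge\omega^{n-\ell},\qquad \alpha_\varphi\in\cA,
\end{equation}
where the constant $c$ is determined by integration. We write
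\[
\mu(\beta)=\beta^k\wedge\omega^{n-k},\qquad Q(\beta)=\frac{\beta^\ell\wedge\omega^{n-\ell}}{\beta^k\wedge\omega^{n-k}},\qquad V=\int_X\mu(\alpha).
\]
The \emph{Hessian quotient flow}, which is the $J$-flow when $(k,\ell)=(n,n-1)$, is
\begin{equation}\label{eq:flow}
\partial_t\varphi_t=-Q(\alpha_{\varphi_t}),\qquad \varphi_0=0 .
\end{equation}
We abbreviate $\alpha_t=\alpha_{\varphi_t}$, $Q_t=Q(\alpha_t)$ and $\mu_t=\mu(\alpha_t)$.

\begin{thm}[{\cite{Sze}, \cite[Theorems 2 and 3]{PT}}]
The flow \eqref{eq:flow} exists for all time. The equation \eqref{eq:hq} is solvable if and only if some $\beta\in\cA$ satisfies $k\beta^{k-1}\wedge\omega^{n-k}-c\ell\beta^{\ell-1}\wedge\omega^{n-\ell}>0$. In this case $\alpha_t$ converges smoothly to the solution.
\end{thm}

Sz\'ekelyhidi conjectured that this condition is numerical. Murakami \cite{Mur} added a conjectural numerical description of $\cK_{k,\omega}$ and proved both statements under the Calabi symmetry. Criteria of this type are now known in dimension three \cite{FZZ}, on projective manifolds \cite{CNX}, and on compact K\"ahler manifolds \cite{FLZZ1}. Semistable classes are treated in \cite{FLZZ2}.

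It remains to understand the flow when the numerical condition fails. For $k=n$ this was done under the Calabi symmetry in \cite{FL,DMS}. Datar, Mete and Song \cite{DMS} predicted that in general the $J$-flow converges to a singular solution at a minimal slope, and that the loss of energy is governed by an analogue of the Harder--Narasimhan filtration. For $k<n$, Murakami \cite[Section 1]{Mur} left the question open even in the symmetric case. We answer it for all $(k,\ell)$ and all $X$. The answer is expressed by the following numerical data.

\begin{defn}\label{def:sub}
Let $\pi:Y\to X$ be a modification with $Y$ K\"ahler, and let $E$ be an effective $\mathbb R$-divisor on $Y$. We call $\gamma=\pi^*[\alpha]-[E]$ a \emph{subclass} of $[\alpha]$ if it is a limit of classes $\gamma_j\in\cK_{k,\pi^*\omega+\ve_j\kappa}$, for some K\"ahler form $\kappa$ on $Y$ and some $\ve_j\searrow0$. Put $\deg_i\gamma=\gamma^i\cdot\pi^*[\omega]^{n-i}$ and, for $\tau>0$,
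\[
W(\tau)=\sup_\gamma\,\bigl(\tau\deg_k\gamma-\deg_\ell\gamma\bigr)_+,\qquad
\zeta=\inf_{\deg_k\gamma>0}\frac{\deg_\ell\gamma}{\deg_k\gamma},
\]
where $\gamma$ runs over all subclasses. We call $\zeta$ the \emph{minimal slope}.
\end{defn}

\begin{thm}\label{thm:A}
There is a unique positive measure $\nu$ with compact support in $(0,\infty)$ such that
\[
W(\tau)=\int(\tau-s)_+\,d\nu(s)\qquad\text{for all }\tau>0.
\]
For every initial form in $\cA$, the push-forward $(Q_t)_*\mu_t$ converges weakly to $\nu$. Moreover, for every convex function $\Phi$ on $(0,\infty)$,
\begin{equation}\label{eq:AB}
\lim_{t\to\infty}\int_X\Phi(Q_t)\,\mu_t=\inf_{\beta\in\cA}\int_X\Phi(Q(\beta))\,\mu(\beta)=\int\Phi\,d\nu .
\end{equation}
\end{thm}

\begin{rem}\mbox{}
\begin{enumerate}
\item[(a)] Murakami's conjecture on $\cK_{k,\omega}$, proved in \cite{FLZZ1}, shows that being a subclass is a numerical condition. Hence $\nu$ depends only on $[\alpha]$ and $[\omega]$. For $k=n$ the condition says that $\gamma$ is nef, and for the $J$-equation $n\zeta$ is the minimal slope of \cite{DMS}.
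\item[(b)] The measure $\nu$ plays the role of the Harder--Narasimhan type, and \eqref{eq:AB} is the counterpart of the Atiyah--Bott formula \cite{AB}. For instance,
\[
\inf_{\beta\in\cA}\int_X\Bigl(Q(\beta)-\frac1c\Bigr)^2\mu(\beta)=2\int_0^\infty\Bigl(W(\tau)-V\Bigl(\tau-\frac1c\Bigr)_+\Bigr)d\tau .
\]
\item[(c)] The measure $\nu$ has mass $V$ and barycenter $1/c$, and $\min\supp\nu=\zeta$. So the infimum in (b) vanishes if and only if $\zeta=1/c$.
\end{enumerate}
\end{rem}

A closed real $(1,1)$-current $T$ is \emph{$k$-positive} if it is the product of a positive measure and a Borel form with values in the closure of the admissible cone. We denote its absolutely continuous part by $T_\ac$. An inequality $Q(T_\ac)\le\tau$ includes the requirement that $T_\ac$ lies in the open cone.

\begin{thm}\label{thm:B}\mbox{}
\begin{enumerate}
\item There is exactly one $k$-positive current $T\in[\alpha]$ with $Q(T_\ac)\le\zeta$ almost everywhere. It satisfies $Q(T_\ac)=\zeta$ almost everywhere, and $\alpha_t\to T$ as currents for every initial form in $\cA$.
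\item There is a quasi-psh function $\psi_*$ with analytic singularities along a proper analytic subset $Z$ such that $\varphi_t-\sup_X\varphi_t\ge\psi_*-C$ for all $t$. Moreover, $Q_t\to\zeta$ locally uniformly on $X\setminus Z$.
\end{enumerate}
\end{thm}

Thus the part of $\nu$ lying above $\zeta$ is carried by mass which concentrates along a single analytic set.

For the $J$-flow, Liu \cite{Liu} proved convergence to the solution at the minimal slope, and he showed that the convergence is smooth off a subvariety; see also \cite{Fu}. We do not prove smooth convergence. The difficulty for $k<n$ is that the potentials are not quasi-psh, so that neither multiplier ideals nor the geodesics of the space of K\"ahler metrics apply to them. We deal with this in two ways. First, an inequality of Aronson--B\'enilan type \cite{ArB} lets us replace $Q_t$ by a difference quotient of $\varphi_t$. Functions of this quotient serve as cutoff functions at no cost in the limit. Second, we replace $\omega$ by $\omega+\beta/N$. This gives an equation of degree $n$ with quasi-psh potentials (compare \cite{CNX}), and a pointwise inequality compares the two equations in $L^1$. The definition of $W$ is modeled on the minimization of perimeter minus a multiple of volume inside a convex body \cite{ACC}.

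The paper is organized as follows. Section \ref{sec:pre} collects the facts that we quote and two simple lemmas. Theorems \ref{thm:A} and \ref{thm:B} are proved in Sections \ref{sec:A} and \ref{sec:B}. In Appendix A, we relate $\nu$ to Sz\'ekelyhidi's inequalities and compute an example.

\section{Preliminaries}\label{sec:pre}
We write $dd^c=\sqrt{-1}\partial\bar\partial$, $S_j=\sigma_j/\binom nj$ and $\Gamma_k=\{S_1,\dots,S_k>0\}\subset\mathbb R^n$. Symmetric functions and subsets of $\mathbb R^n$ are applied to forms through their eigenvalues with respect to $\omega$. This preserves smoothness, monotonicity and convexity. In particular, $Q=S_\ell/S_k$.

\begin{prop}[see \cite{Gar,Spr}]\label{prop:sym}\mbox{}
\begin{enumerate}
\item On $\Gamma_k$, the function $Q^{-1/(k-\ell)}$ is concave and has positive partial derivatives. Hence $Q$ and $\log Q$ are convex, and $Q(\beta+\beta')\le Q(\beta)$ for $\beta'\in\bar\Gamma_k$.
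\item On $\Gamma_k$, we have $S_{k+1}/S_k\le Q^{-1/(k-\ell)}\le S_k^{1/k}$, where $S_{n+1}=0$.
\item If $j\le k$ and $\beta_1,\dots,\beta_j\in\bar\Gamma_k$, then $\beta_1\wedge\dots\wedge\beta_j\wedge\omega^{n-j}\ge0$.
\end{enumerate}
\end{prop}

By (2), each set $\{|\lambda|\le\Lambda,\ Q(\lambda)\le M\}$ is a compact subset of $\Gamma_k$. Since $k\ge2$, we have $|\beta|\le\operatorname{tr}_\omega\beta$ on $\Gamma_k$. Thus $\cA$ is bounded in $L^1$, and the potentials of its elements, normalized by $\sup=0$, are relatively compact in $W^{1,1}$.

For $\tau>0$, put
\begin{align*}
G_\tau(\beta)&=\tau\beta^k\wedge\omega^{n-k}-\beta^\ell\wedge\omega^{n-\ell}=(\tau-Q(\beta))\,\mu(\beta),\\
\Omega_\tau(\beta)&=k\tau\beta^{k-1}\wedge\omega^{n-k}-\ell\beta^{\ell-1}\wedge\omega^{n-\ell}.
\end{align*}
The derivative of $G_\tau$ in a direction $\xi$ is $\xi\wedge\Omega_\tau(\beta)$. Hence $dQ_\beta(\xi)\,\mu(\beta)=-\xi\wedge\Omega_{Q(\beta)}(\beta)$. It follows that $\Omega_{Q(\beta)}(\beta)$ is positive definite and pairs nonnegatively with $\bar\Gamma_k$. By convexity,
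\begin{equation}\label{eq:tangent}
(\beta'-\beta)\wedge\Omega_{Q(\beta)}(\beta)\ge\bigl(Q(\beta)-Q(\beta')\bigr)\mu(\beta)\qquad(\beta,\beta'\in\Gamma_k).
\end{equation}

\begin{lem}\label{lem:cut}
Let $D$ be a smooth function with $|D|\le M$ and $dd^cD=\eta(\beta-\beta')$, where $\beta,\beta'\in\cA$ and $\eta>0$. Let $\Theta=\beta_1\wedge\dots\wedge\beta_{j-1}\wedge\omega^{n-j}$ with $j\le k$ and $\beta_i\in\cA$. Then for every smooth function $\chi$ on $\mathbb R$,
\[
\int_X|dd^c\chi(D)\wedge\Theta|\le C\eta,
\]
where $C$ depends only on $[\alpha]$, $[\omega]$, $M$ and $\chi$.
\end{lem}
\begin{proof}
By Proposition \ref{prop:sym} (3), we have $\Theta\ge0$ and $\int|dd^cD\wedge\Theta|\le\eta\int(\beta+\beta')\wedge\Theta=C\eta$. Since $\Theta$ is closed, $\int dD\wedge d^cD\wedge\Theta=-\int D\,dd^cD\wedge\Theta\le CM\eta$.
\end{proof}

\begin{lem}\label{lem:lsc}
Let $F$ be a symmetric convex function on an open convex subset of $\mathbb R^n$, whose sublevel sets are closed in $\mathbb R^n$. Suppose that smooth forms $\beta_j$ converge to a current $T$ with measure coefficients, and that $(F(\beta_j)-\tau)_+\to0$ in $L^1$. Then $F(T_\ac)\le\tau$ almost everywhere.
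\end{lem}
\begin{proof}
Work in a local unitary frame. By Jensen's inequality, the average of $T$ against any smooth probability density lies in $\{F\le\tau\}$. Let the density shrink to a Lebesgue point.
\end{proof}

We say that a quasi-psh function $\psi$ has \emph{analytic singularities} if it is smooth off a proper analytic set $Z_\psi=\{\psi=-\infty\}$, and if there is a modification $\pi:Y\to X$ with $Y$ K\"ahler such that $\pi^*\alpha_\psi=b+[E]$. Here $b$ is a smooth form and $E$ is an effective $\mathbb R$-divisor. Such a function is continuous with values in $[-\infty,\infty)$.

The next theorem refines Demailly's regularization \cite{Dem} and rests on an idea of Liu \cite{Liu}. The approximants are regularized maxima of local Bergman potentials.

\begin{thm}[{\cite[Proposition 2.8]{FLZZ2}}]\label{thm:reg}
Let $\mathcal C\subset\mathbb R^n$ be closed, convex and symmetric, with $\mathcal C+\bar\Gamma_n\subset\mathcal C$. Let $u$ be quasi-psh with $(\alpha_u)_\ac\in\mathcal C$ almost everywhere. For every $\delta>0$, there is $\psi\ge u$ with analytic singularities such that $\alpha_\psi+\delta\omega\in\mathcal C$ off $Z_\psi$.
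\end{thm}

\begin{thm}\label{thm:hess}
Let $(Y,\kappa)$ be a compact K\"ahler manifold of dimension $n$, and let $\theta$ be a smooth closed form with $[\theta]\in\cK_{k,\kappa}$.
\begin{enumerate}
\item \textup{(\cite{DK,Sze})} The class $[\theta]$ contains an admissible form $\theta'$ such that $\theta'^k\wedge\kappa^{n-k}/\kappa^n$ is constant.
\item \textup{(\cite{CM})} For a smooth function $\phi$, the largest $\theta$-$(\kappa,k)$-subharmonic function $u\le\phi$ is $C^{1,1}$, and $\theta_u^k\wedge\kappa^{n-k}=0$ on $\{u<\phi\}$.
\end{enumerate}
\end{thm}

Finally, $\rmax$ denotes a regularized maximum of two variables which equals $\max$ when they differ by at least $1$. The form $\alpha+dd^c\rmax(u,v)$ dominates a convex combination of $\alpha_u$ and $\alpha_v$ at each point.

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}
\subsection{Set-up}
Long-time existence is the first assertion of \cite[Theorem 2]{PT}. It applies with no assumption on the class, because $-Mt$ is a parabolic $\mathcal C$-subsolution when $M$ is large. In this subsection and the next, we allow any initial value with $\alpha_{\varphi_0}\in\cA$. Put $\Omega_t=\Omega_{Q_t}(\alpha_t)$ and $L_tf=dd^cf\wedge\Omega_t/\mu_t$, so that $\partial_tQ_t=L_tQ_t$.

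\begin{lem}\label{lem:basic}\mbox{}
\begin{enumerate}
\item $\min Q_t$ is nondecreasing and $\max Q_t$ is nonincreasing. In particular, $C^{-1}\le Q_t\le C$ and $\mu_t\ge C^{-1}\omega^n$.
\item For two solutions $\varphi$ and $\varphi'$, the quantity $\sup(\varphi_t-\varphi'_t)$ is nonincreasing.
\item The function $tQ_t$ is nondecreasing in $t$ at every point.
\item For a smooth convex function $\Phi$, the integral $\int\Phi(Q_t)\mu_t$ is nonincreasing.
\end{enumerate}
\end{lem}
\begin{proof}
Parts (1) and (2) follow from the maximum principle and Proposition \ref{prop:sym}. For (3), put $y=\partial_t\log Q_t=Q_t^{-1}L_tQ_t$. Since $\log Q$ is convex,
\[
\partial_ty\ge Q_t^{-1}L_t(\partial_tQ_t)=Q_t^{-1}L_t(Q_ty)=L_ty+(\text{terms linear in }dy)+y^2 .
\]
The maximum principle gives $y\ge-1/t$. For (4), note that $Q_t\mu_t=\alpha_t^\ell\wedge\omega^{n-\ell}$. Integrating by parts,
\begin{align*}
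\frac d{dt}\int\Phi(Q_t)\mu_t&=\int\Phi'(Q_t)\,\partial_t(Q_t\mu_t)+\int\bigl(\Phi(Q_t)-Q_t\Phi'(Q_t)\bigr)\partial_t\mu_t\\
&=-\int\Phi''(Q_t)\,dQ_t\wedge d^cQ_t\wedge\Omega_t\le0.\qedhere
\end{align*}
\end{proof}

\subsection{The limit measure}
By Lemma \ref{lem:basic} (1) and (4), the measures $(Q_t)_*\mu_t$ converge weakly to a measure $\nu$ with compact support in $(0,\infty)$.

\begin{prop}\label{prop:indep}
The measure $\nu$ does not depend on the initial value, and \eqref{eq:AB} holds.
\end{prop}
\begin{proof}
Fix $\ve>0$, and put $t'=(1+\ve)t$ and $D=(\varphi_t-\varphi_{t'})/(\ve t)$. This is the mean of $Q_s$ over $[t,t']$, so $D\ge Q_t/(1+\ve)$ by Lemma \ref{lem:basic} (3).

Let $I$ be the functional with $dI_\varphi(f)=\int f\,\mu(\alpha_\varphi)$. It is concave by Proposition \ref{prop:sym} (3), and $\frac d{dt}I(\varphi_t)=-V/c$. Therefore
\[
-\ve t\int D\,\mu_t\ge I(\varphi_{t'})-I(\varphi_t)=-\ve t\,V/c,
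\]
that is, $\int D\mu_t\le\int Q_t\mu_t$. Together with the lower bound for $D$, this gives
\begin{equation}\label{eq:DQ}
\int|D-Q_t|\,\mu_t\le2\int(Q_t-D)_+\,\mu_t\le2\ve V/c .
\end{equation}

Let $\varphi'$ be another solution, and define $D'$, $\alpha'_t$, $Q_t'$ and $\mu'_t$ accordingly. By Lemma \ref{lem:basic} (2), we have $|\varphi_t-\varphi_t'|\le C$, so $D-D'\to0$ uniformly as $t\to\infty$. For smooth $\Phi$, Lemma \ref{lem:cut} with $\eta=1/(\ve t)$ gives
\[
\int\Phi(D)(\mu_t-\mu_t')=\int(\varphi_t-\varphi_t')\,dd^c\Phi(D)\wedge\sum_{i=0}^{k-1}\alpha_t^i\wedge(\alpha_t')^{k-1-i}\wedge\omega^{n-k}\longrightarrow0 .
\]
Applying \eqref{eq:DQ} to both solutions, we see that the limits of $\int\Phi(Q_t)\mu_t$ and $\int\Phi(Q_t')\mu'_t$ differ by at most $C\ve$. As $\ve$ is arbitrary, they agree. Now start the flow at any $\beta\in\cA$. Lemma \ref{lem:basic} (4) gives $\int\Phi(Q(\beta))\mu(\beta)\ge\int\Phi\,d\nu$ for convex $\Phi$, which proves \eqref{eq:AB}.
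\end{proof}

Taking $\Phi(s)=(\tau-s)_+$, we obtain
\[
w(\tau):=\inf_{\beta\in\cA}\int_XG_\tau(\beta)_+=\int(\tau-s)_+\,d\nu(s).
\]
Since $\nu=w''$, Theorem \ref{thm:A} is reduced to the equality $w=W$.

\subsection{The upper bound for subclasses}
\begin{prop}\label{prop:weak}
We have $W\le w$. In particular, $0\le\deg_k\gamma\le V$ for every subclass $\gamma$.
\end{prop}
\begin{proof}
Let $\beta\in\cA$. Let $\gamma$ and $\gamma_j$ be as in Definition \ref{def:sub}, and put $\kappa_j=\pi^*\omega+\ve_j\kappa$. Choose smooth closed forms $\xi_j\in\gamma_j-\gamma$ which converge smoothly to $0$. Write $[E]=\theta_E+dd^c\rho$ with $\theta_E$ smooth. Then $\theta_j=\pi^*\beta-\theta_E+\xi_j$ represents $\gamma_j$, and
\[
\theta_j+dd^c(-\rho)=\pi^*\beta+\xi_j\qquad\text{off }E .
\]
Apply Theorem \ref{thm:hess} (2) to $\theta_j$, $\kappa_j$ and the smooth function $\phi=-\rmax(\rho,-M)$. For fixed $j$, the envelope $u$ is bounded above independently of $M$. Indeed, it is quasi-subharmonic and lies below $-\rho$ on a ball disjoint from $E$. So for large $M$ we have $\phi=-\rho$ near the contact set $B=\{u=\phi\}$, and hence $\theta_j+dd^cu=\pi^*\beta+\xi_j$ almost everywhere on $B$. Off $B$, the $k$-th Hessian measure of $u$ vanishes and the $\ell$-th is nonnegative. Consequently,
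\[
\tau\gamma_j^k[\kappa_j]^{n-k}-\gamma_j^\ell[\kappa_j]^{n-\ell}\le\int_Y\Bigl(\tau(\pi^*\beta+\xi_j)^k\wedge\kappa_j^{n-k}-(\pi^*\beta+\xi_j)^\ell\wedge\kappa_j^{n-\ell}\Bigr)_+ .
\]
Letting $j\to\infty$ gives $\tau\deg_k\gamma-\deg_\ell\gamma\le\int G_\tau(\beta)_+$. The right-hand side is at most $\tau V$, so $\deg_k\gamma\le V$ follows as $\tau\to\infty$. The numbers $\deg_k\gamma$ and $\deg_\ell\gamma$ are limits of positive numbers.
\end{proof}

\subsection{An auxiliary equation of degree $n$}
Let $N$ be large, and put $h(x)=x/(1+x/N)$ for $x>-N$. This function is concave and increasing, and $h(x)\le x$. If $\beta$ has eigenvalues $\lambda_i$ and $\omega_\beta:=\omega+\beta/N>0$, then the eigenvalues of $\beta$ with respect to $\omega_\beta$ are $h(\lambda_i)$. Let
\[
\cU=\{\lambda : \lambda_i>-N,\ h(\lambda)\in\Gamma_k\}\subset\Gamma_k .
\]
This set is convex, and $\alpha\in\cU$ because $N$ is large. On $\cU$ we have $-(n-1)N<h(\lambda_i)<N$. Since $1+\lambda_i/N=(1-h(\lambda_i)/N)^{-1}$, it follows that $\omega_\beta>\omega/n$.

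Throughout this subsection, $F$ is a smooth symmetric convex function on $\Gamma_k$ with negative partial derivatives and $F\ge Q$. The function $F^N=F\circ h$ is convex and decreasing on $\cU$, and $F^N\ge F$. On a sublevel set of $F^N$, the vector $h(\lambda)$ stays in a compact subset of $\Gamma_k$. Hence the sublevel sets are closed, and $dF^N$ is bounded on them. For $F=Q$, we put
\begin{align*}
\mu^N(\beta)&=\beta^k\wedge\omega_\beta^{n-k},\\
G^N_\tau(\beta)&=\tau\beta^k\wedge\omega_\beta^{n-k}-\beta^\ell\wedge\omega_\beta^{n-\ell}=(\tau-Q^N(\beta))\,\mu^N(\beta).
\end{align*}
For $\beta\in\cA$, the integrals of these forms are cohomological. They differ from those of $\mu(\beta)$ and $G_\tau(\beta)$ by $O(1/N)$.

The forms $G_\tau(\beta)$ and $G_\tau^N(\beta)$ need not be close at a given point. The following one-sided comparison holds nevertheless.

\begin{lem}\label{lem:compare}
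If $\beta\in\cA$ takes values in $\cU$, then
\[
\int G_\tau(\beta)_+\le\int G^N_\tau(\beta)_++C/N .
\]
The constant $C$ is independent of $\beta$ and $N$, and is locally bounded in $\tau>0$.
\end{lem}
\begin{proof}
Fix a point. For $0\le s\le1/N$, put $p_j(s)=\beta^j\wedge(\omega+s\beta)^{n-j}$, so that $p_j'=(n-j)p_{j+1}$. The eigenvalues $\lambda_i(s)=\lambda_i/(1+s\lambda_i)$ of $\beta$ with respect to $\omega+s\beta$ are nonincreasing in $s$. So $\lambda(s)\in\Gamma_k$ and $Q(\lambda(s))\ge Q(\beta)$. As $\ell+1\le k$, the function $p_\ell$ is increasing.

Suppose that $Q(\beta)\ge\tau$ at the point. Then Proposition \ref{prop:sym} (2) gives $(\log p_k)'\le(n-k)\tau^{-1/(k-\ell)}$, and hence $\mu^N(\beta)\le(1+C/N)\mu(\beta)$. We conclude that the negative parts satisfy
\[
G_\tau(\beta)_-\le G_\tau^N(\beta)_-+(C/N)\,\mu(\beta)
\]
at every point. Integrate this inequality and use $\int G_\tau(\beta)=\int G^N_\tau(\beta)+O(1/N)$.
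\end{proof}

\begin{lem}\label{lem:approx}
Let $g$ be a smooth concave function on $\mathbb R$ with $g'\le-\eta<0$. For every $\ve>0$, there is a smooth function $v$ with $\alpha_v\in\cU$ and $|F^N(\alpha_v)-g(v)|\le\ve$.
\end{lem}
\begin{proof}
Consider the flow $\partial_tv=g(v)-F^N(\alpha_v)$ with $v_0=0$, and let $\mathcal L=-dF^N\circ dd^c$. We have $(\partial_t-\mathcal L)\partial_tv=g'(v)\partial_tv$, so $|\partial_tv|\le Ce^{-\eta t}$. Thus $v$ and $F^N(\alpha_v)$ are bounded, and so are the coefficients of $\mathcal L$.

Put $y=\operatorname{tr}_\omega\alpha_v+nN$. Then $y\ge N$ and $|\alpha_v|\le Cy$. Apply the Laplacian to the equation. The convexity of $F^N$ and the concavity of $g$ give nonpositive terms, and $g'(v)\Delta v\le C$. Since $\omega$ and $\alpha_v$ are closed, commuting derivatives produces only a curvature term bounded by $C|\alpha_v|$. Therefore $(\partial_t-\mathcal L)y\le Cy$.

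Hence $\alpha_v$ stays in a compact subset of $\cU$ on every finite time interval. The parabolic Evans--Krylov estimate \cite{Chu} and the Schauder estimates give existence for all time. It suffices to take $v_t$ with $t$ large.
\end{proof}

\begin{lem}\label{lem:limit}
Let $v_j$ be smooth functions with $\alpha_{v_j}\in\cU$. Suppose that $\sup v_j$ is bounded and that $(F^N(\alpha_{v_j})-\tau)_+\to0$ in $L^1$. Then a subsequence converges in $L^1$ to a quasi-psh function $u$. For every $\delta>0$, there is $\psi\ge u$ with analytic singularities such that $F^N(\alpha_\psi)\le\tau+\delta$ off $Z_\psi$.
\end{lem}
\begin{proof}
The functions $v_j$ are $(\alpha+N\omega)$-psh, so a subsequence converges. Apply Lemma \ref{lem:lsc}, and then Theorem \ref{thm:reg} with $\mathcal C=\{F^N\le\tau\}$. A small shift of $\lambda\in\mathcal C$ changes $h(\lambda)$ and $F^N(\lambda)$ by a uniformly small amount.
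\end{proof}

\subsection{Construction of subclasses}
\begin{lem}\label{lem:class}
Let $\psi$ have analytic singularities, with $\pi^*\alpha_\psi=b+[E]$. Suppose that $\alpha_\psi\in\cU$ and that $Q^N(\alpha_\psi)$ is bounded off $Z_\psi$. Then $\gamma=[b]$ is a subclass. If $N\ge N_0$, then
\[
\tau\deg_k\gamma-\deg_\ell\gamma\ge\int_{X\setminus Z_\psi}G_\tau^N(\alpha_\psi)-C\tau/N,
\]
where $C$ and $N_0$ depend only on $[\alpha]$ and $[\omega]$.
\end{lem}
\begin{proof}
Take a K\"ahler form $\kappa$ on $Y$ and a constant $K>1$. Put
\[
\omega_\ve=\pi^*\omega+\ve\kappa,\qquad b_\ve=b+N(K-1)\ve\kappa,\qquad\omega'=\pi^*\omega+b/N\ge0 .
\]
Then $\omega_\ve+b_\ve/N=\omega'+K\ve\kappa$ is K\"ahler. On a dense open subset of $Y$, the form $\omega'$ is positive, and the eigenvalues of $\pi^*\omega$ with respect to $\omega'$ are $1-h(\lambda_i)/N$. Here $h(\lambda)$ stays in a compact subset of $\Gamma_k$.

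The Rayleigh quotient of $\omega_\ve$ with respect to $\omega'+K\ve\kappa$ exceeds that of $\pi^*\omega$ with respect to $\omega'$ by at most $1/K$. By the min-max principle, the eigenvalues of $b_\ve$ with respect to $\omega_\ve+b_\ve/N$ are at least $h(\lambda_i)-N/K$. They are also less than $N$. If $K$ is large, they therefore lie in a compact subset of $\Gamma_k$, and by continuity this holds on all of $Y$. So $b_\ve\in\cU$ with respect to $\omega_\ve$ for every $\ve>0$, and $\gamma$ is a subclass.

For $0\le s\le1/N$, the form $\kappa_s=\omega_\ve+sb_\ve\ge\pi^*\omega/n$ is K\"ahler, and $b_\ve$ is admissible with respect to it. Put $p_j(s)=[b_\ve]^j[\kappa_s]^{n-j}$. As before, $p_\ell(0)\le p_\ell(1/N)$. By Theorem \ref{thm:hess} (1), the class $[b_\ve]$ has a representative for which $S_k$, computed with respect to $\kappa_s$, is constant. Integrating the inequality $S_{k+1}\le S_k^{1+1/k}$ for this representative, we get
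\[
p_k'=(n-k)p_{k+1}\le(n-k)\,p_0^{-1/k}p_k^{1+1/k}\le Cp_k^{1+1/k}.
\]
By Proposition \ref{prop:weak}, $p_k(0)\le V+1$ for small $\ve$. Hence $p_k(1/N)\le p_k(0)+C/N$ for $N\ge N_0$, and
\[
\tau p_k(0)-p_\ell(0)\ge\tau p_k(1/N)-p_\ell(1/N)-C\tau/N .
\]
The assertion follows as $\ve\to0$.
\end{proof}

\begin{prop}\label{prop:strong}
Suppose that $w(\tau)>0$. For all large $N$ and all $\tau'>\tau$, there is $\psi'$ with analytic singularities such that $Q^N(\alpha_{\psi'})\le\tau'$ off $Z_{\psi'}$ and
\[
\int_{X\setminus Z_{\psi'}}G^N_{\tau'}(\alpha_{\psi'})\ge w(\tau)-C/N,
\]
where $C$ is the constant of Lemma \ref{lem:compare}.
\end{prop}
\begin{proof}
Assume that $C/N<w(\tau)$. For small $\ve>0$, apply Lemma \ref{lem:approx} with $F=Q$, $g(s)=\tau-\ve s-e^{s/\ve}$ and error $\ve/2$. The resulting function $v=v_\ve$ satisfies $v\le1$, because $Q^N>0$. It also satisfies
\begin{equation}\label{eq:v}
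Q^N(\alpha_v)\le\tau+\ve(1+|v|)\ \text{ on }X,\qquad Q^N(\alpha_v)\ge\tau\ \text{ on }\{v\le-1\}.
\end{equation}
By Lemma \ref{lem:compare},
\begin{equation}\label{eq:mass}
\int_{\{v>-1\}}G_\tau^N(\alpha_v)_+=\int_XG_\tau^N(\alpha_v)_+\ge w(\tau)-C/N>0 .
\end{equation}
In particular, $|\sup v|\le1$. So Lemma \ref{lem:limit} applies along a sequence $\ve\to0$. It gives $u=\lim v_\ve$ and $\psi\ge u$ with $Q^N(\alpha_\psi)\le\tau+\delta$.

Put $\psi'=(1-\delta)\psi-R$, where $R>0$ is so large that $\psi'\le-2$. By convexity, $Q^N(\alpha_{\psi'})\le\tau'$ if $\delta$ is small. Choose $L>3$ with $\delta L>R+2$, and let $U=\{\psi>-L\}$. By Hartogs' lemma, $v\le\max(\psi,-L)+1$ on $X$ for small $\ve$. Hence $\{v>-1\}\subset U$, and $v<\psi'-1$ near $\partial U$.

We can therefore define a smooth function $\tilde v$ on $X\setminus Z_\psi$ by $\tilde v=\rmax(v,\psi')$ on $U$ and $\tilde v=\psi'$ elsewhere. Wherever $v$ contributes to $\tilde v$, we have $v\ge-L-R-1$. There $Q^N(\alpha_v)\le\tau'$ for small $\ve$, by \eqref{eq:v}. Thus $G^N_{\tau'}(\alpha_{\tilde v})\ge0$ everywhere. Moreover, $\tilde v=v$ on $\{v>-1\}$, and $\tilde v-\psi'$ has compact support in $X\setminus Z_\psi$. By Stokes' theorem,
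\[
\int_{X\setminus Z_\psi}G^N_{\tau'}(\alpha_{\psi'})=\int_{X\setminus Z_\psi}G^N_{\tau'}(\alpha_{\tilde v})\ge\int_{\{v>-1\}}G^N_{\tau}(\alpha_v)_+ .
\]
The assertion follows from \eqref{eq:mass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose that $w(\tau)>0$. Proposition \ref{prop:strong} and Lemma \ref{lem:class} give a subclass $\gamma$ with $\tau'\deg_k\gamma-\deg_\ell\gamma\ge w(\tau)-C/N$. As $\deg_k\gamma\le V$, we get
\[
W(\tau)\ge w(\tau)-C/N-(\tau'-\tau)V .
\]
Letting $\tau'\to\tau$ and $N\to\infty$ gives $W\ge w$. Propositions \ref{prop:indep} and \ref{prop:weak} complete the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}
\subsection{The minimal slope}
We return to the normalization $\varphi_0=0$. Put
\[
\zeta_0=\lim_{t\to\infty}\min Q_t,\quad m(t)=\sup\varphi_t+\zeta_0t,\quad\tilde\varphi_t=\varphi_t-\sup\varphi_t,\quad D_t=\frac{\varphi_t-\varphi_{2t}}t .
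\]

\begin{lem}\label{lem:slope}\mbox{}
\begin{enumerate}
\item We have $0\le m(t)=o(t)$ and $D_t\le\zeta_0+(m(t)-\tilde\varphi_{2t})/t$.
\item Let $0<\theta<1$. For large $t$, we have $|Q_t-\zeta_0|\le C\theta$ on $\{D_t\le\zeta_0+\theta^2\}$, where $C$ depends only on $\zeta_0$.
\item We have $Q_t\to\zeta_0$ in $L^1(\omega^n)$, and $\zeta_0=\zeta$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The inequality $\varphi_t\le-\int_0^t\min Q_s\,ds$ gives $m(t)\le o(t)$. Let $x$ be a minimum point of $Q_{t+s}$. By Lemma \ref{lem:basic} (3), we have $Q_r(x)\le(1+s/t)\zeta_0$ for $t\le r\le t+s$. By Lemma \ref{lem:basic} (2),
\[
\sup\varphi_s\ge\sup(\varphi_{t+s}-\varphi_t)\ge-s(1+s/t)\zeta_0 .
\]
Letting $t\to\infty$ gives $m(s)\ge0$. The bound for $D_t$ follows from $\tilde\varphi_t\le0$ and $m(2t)\ge0$.

(2) For large $t$, we have $Q_s\ge\zeta_0-\theta^2$ for all $s\ge t$. We also have $Q_s\ge Q_t/(1+\theta)$ for $t\le s\le(1+\theta)t$. Averaging over $[t,2t]$,
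\[
D_t\ge\frac{\theta}{1+\theta}Q_t+(1-\theta)(\zeta_0-\theta^2).
\]
So $Q_t\le(1+\theta)(\zeta_0+2\theta)$ on the given set.

(3) Since $\tilde\varphi_t$ is bounded in $L^1$, part (1) gives $(D_t-\zeta_0)_+\to0$ in $L^1$. By (2), the bounded functions $Q_t$ converge to $\zeta_0$ in measure. As $\mu_t\ge C^{-1}\omega^n$, the measure $\nu$ has an atom at $\zeta_0$. It is supported in $[\zeta_0,\infty)$. Hence $W(\tau)>0$ exactly when $\tau>\zeta_0$. By definition, $W(\tau)>0$ exactly when $\tau>\zeta$.
\end{proof}

\subsection{Convergence as currents}
\begin{proof}[Proof of Theorem \ref{thm:B} \textup{(1)}]
Any limit point of $\alpha_t$ is a $k$-positive current. By Lemmas \ref{lem:lsc} and \ref{lem:slope} (3), it satisfies $Q(T_\ac)\le\zeta$ almost everywhere. Now let $T=\alpha+dd^cu$ be \emph{any} $k$-positive current with this property, normalized by $\sup u=0$. It suffices to prove that $\alpha_t\to T$ and $Q(T_\ac)=\zeta$.

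Put $z=u-\tilde\varphi_t$. The singular part of $T$ pairs nonnegatively with $\Omega_t$. So \eqref{eq:tangent} gives
\[
(\partial_t-L_t)(u-\varphi_t-\zeta t)\le0
\]
in the sense of distributions. Testing against nonnegative solutions of the backward adjoint equation, whose total mass is constant, we obtain $u-\varphi_t-\zeta t\le0$. That is, $z\le m(t)$. With $f(s)=\log(1+e^s)$, it follows that
\[
0\le f(z)\le m(t)+1=o(t).
\]

Let $\Theta$ be either $\Omega_t$ or $\Theta_t:=\alpha_t^{k-1}\wedge\omega^{n-k}$. Both pair nonnegatively with $\bar\Gamma_k$. We have the chain rule
\begin{equation}\label{eq:chain}
dd^cf(z)\wedge\Theta\ge f'(z)(T_\ac-\alpha_t)\wedge\Theta+f''(z)\,dz\wedge d^cz\wedge\Theta .
\end{equation}
To see this, mollify $z\in W^{1,1}$ in a chart and use Fatou's lemma. The singular part of $T$ contributes a nonnegative term, up to a commutator which tends to $0$ in $L^1$ because $\Theta$ is smooth.

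For $\Theta=\Theta_t$, the right-hand side of \eqref{eq:chain} is at least $-\mu_t$, while the left-hand side has total mass zero. Hence
\begin{equation}\label{eq:TV}
\int|dd^cf(z)\wedge\Theta_t|\le2V .
\end{equation}

Fix $0<\theta<1$. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\zeta+\theta^2/2]$ and to $0$ on $[\zeta+\theta^2,\infty)$. We have $\Omega_t=\Omega_\zeta(\alpha_t)+k(Q_t-\zeta)\Theta_t$, and $\Omega_\zeta(\alpha_t)$ is closed. By Lemma \ref{lem:cut} with $\eta=1/t$, Lemma \ref{lem:slope} (2) and \eqref{eq:TV},
\begin{align*}
\int\chi(D_t)\,dd^cf(z)\wedge\Omega_t&\le\int f(z)\,dd^c\chi(D_t)\wedge\Omega_\zeta(\alpha_t)+C\theta\\
&\le C_\theta\frac{m(t)+1}t+C\theta
\end{align*}
for large $t$. We combine this with \eqref{eq:chain} for $\Theta=\Omega_t$, with \eqref{eq:tangent}, and with $Q_t\ge\zeta-\theta^2$. The result is
\begin{equation}\label{eq:key}
\limsup_{t\to\infty}\int\chi(D_t)\Bigl(f'(z)\bigl(\zeta-Q(T_\ac)\bigr)\mu_t+f''(z)\,dz\wedge d^cz\wedge\Omega_t\Bigr)\le C\theta .
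\end{equation}

Both terms of the integrand are nonnegative. Consider the set where $\chi(D_t)=1$, $|\alpha_t|\le\Lambda$ and $|z|\le\Lambda$. Its complement has volume at most $C/\Lambda+o(1)$. On this set $\alpha_t$ lies in a compact subset of $\Gamma_k$. So the integrand is at least
\[
c_\Lambda\bigl(\zeta-Q(T_\ac)+|dz|^2\bigr)\omega^n
\]
there, with $c_\Lambda>0$ independent of $t$ and $\theta$. Letting $\theta\to0$ and then $\Lambda\to\infty$, we find that $Q(T_\ac)=\zeta$ almost everywhere and that $dz\to0$ in measure. Since $\{\tilde\varphi_t\}$ is relatively compact in $W^{1,1}$, each of its limit points differs from $u$ by a constant. Thus $\alpha_t\to T$.
\end{proof}

\subsection{The singular set}
For $\lambda\in\Gamma_k$, put
\[
P_i(\lambda)=\lim_{s\to\infty}Q(\lambda+se_i)=\frac{\partial_iS_\ell}{\partial_iS_k}(\lambda),\qquad P=\max_iP_i .
\]
These functions are convex and nonincreasing in each variable, and $P<Q$. The inequality $P(\beta)\le\tau$ is equivalent to $\Omega_\tau(\beta)\ge0$. The next proposition gives a singular $\mathcal C$-subsolution, in the sense of \cite{Sze}, at the minimal slope.

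\begin{prop}\label{prop:gap}
There are $N$, $\delta>0$ and $\psi_*\le0$ with analytic singularities such that $Q^N(\alpha_{\psi_*})\le\zeta+2$ and $P(h(\alpha_{\psi_*}))\le\zeta-\delta/2$ off $Z_{\psi_*}$.
\end{prop}
\begin{proof}
Choose $\Lambda$ so that, for every $\beta\in\cA$, the set $\{|\beta|>\Lambda\}$ has at most a quarter of the volume of $X$. Choose $0<\ve<1$ so that $P+\ve\le Q$ on the compact set $\{|\lambda|\le2\Lambda,\ Q\le\zeta+2\}$. We shall choose $\theta\ll\ve$, and then $\delta\ll\theta$. Put $\tau=\zeta+2\theta$ and
\[
F=\delta\log\Bigl(e^{Q/\delta}+\sum_ie^{(P_i+\ve)/\delta}\Bigr).
\]
This function satisfies the assumptions of Lemmas \ref{lem:approx} and \ref{lem:limit}, and
\begin{equation}\label{eq:F}
\max(Q,P+\ve)\le F\le\max(Q,P+\ve)+n\delta\le Q+\ve+n\delta .
\end{equation}
Since $w(\zeta+\delta/2)>0$, Proposition \ref{prop:strong} gives $N\ge1/\delta$ and $\psi\le0$ with analytic singularities such that $Q^N(\alpha_\psi)\le\zeta+\delta$. For $0<\eta<\delta$, Lemma \ref{lem:approx} gives $v$ with
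\[
|F^N(\alpha_v)-D|\le\eta,\qquad D:=-\eta v .
\]
At a minimum point of $v$ we have $\alpha_v\ge\alpha$. Hence $|D|\le C$, with $C$ independent of the parameters. Also $\|D-\min D\|_{L^1}\le C\eta$.

We claim that $\min D<\zeta+\ve-\delta$ for all small $\eta$. Granting this, apply Lemma \ref{lem:limit} to the functions $v-\sup v$ as $\eta\to0$. We obtain $\psi_*$ with $F^N(\alpha_{\psi_*})\le\zeta+\ve-\delta/2$. After subtracting a constant, the proposition follows from \eqref{eq:F}.

Suppose that $\min D\ge\zeta+\ve-\delta$ for some arbitrarily small $\eta$. By \eqref{eq:F}, we have $Q^N(\alpha_v)\ge\zeta-(n+2)\delta$ everywhere. So Lemma \ref{lem:compare} gives
\begin{equation}\label{eq:small}
\int G_\tau(\alpha_v)_+\le C\theta .
\end{equation}
At a maximum point $x$ of $\psi-v$ we have $\alpha_v\ge\alpha_\psi$, and so $D(x)\le\zeta+\ve+(n+2)\delta$. As $\psi\le0$, it follows that
\[
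z:=\psi-v+\sup v\le\frac{D(x)-\min D}\eta\le\frac{(n+3)\delta}\eta .
\]

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ below $\zeta+\ve+\theta/2$ and to $0$ above $\zeta+\ve+\theta$. Since $\min D\le D(x)$, we have $\chi(D)=1$ outside a set whose volume tends to $0$ with $\eta$. Choose $L>0$ so that $\{\psi<-L\}$ has at most a quarter of the volume. Let $f$ be a smooth convex function with $f=0$ on $(-\infty,-L-1]$ and $f'=1$ on $[-L,\infty)$. Then $f(z)$ has compact support in $X\setminus Z_\psi$, and $f'(z)=1$ on $\{\psi\ge-L\}$. Put
\[
\Theta=\int_0^1\Omega_\tau\bigl((1-s)\alpha_v+s\alpha_\psi\bigr)\,ds .
\]
This form is closed, and $dd^cz\wedge\Theta=G_\tau(\alpha_\psi)-G_\tau(\alpha_v)\ge-G_\tau(\alpha_v)$.

On the support of $\chi(D)$, we have $P(\alpha_v)\le F^N(\alpha_v)-\ve\le\tau$ and $P(\alpha_\psi)\le\tau$. So $\Theta\ge0$ there, by the convexity of $P$. Near the support of $f(z)$, the form $\alpha_\psi$ agrees with $\alpha+dd^c\rmax(\psi,-L')\in\cA$ for large $L'$. Hence Lemma \ref{lem:cut} applies and gives
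\begin{equation}\label{eq:flux}
\begin{split}
-\int\chi(D)f'(z)\,G_\tau(\alpha_v)&\le\int\chi(D)\,dd^cf(z)\wedge\Theta\\
&=\int f(z)\,dd^c\chi(D)\wedge\Theta\le C_\theta\bigl(\delta+\eta(L+1)\bigr),
\end{split}
\end{equation}
where $C_\theta$ is independent of $\delta$, $N$, $\psi$ and $\eta$.

The set $B=\{\chi(D)=1,\ \psi\ge-L,\ |\alpha_v|\le\Lambda\}$ has at least a quarter of the volume. On $B$ we have $|h(\alpha_v)|\le2\Lambda$ and $Q^N(\alpha_v)\le\zeta+2$. By the choice of $\ve$ and by \eqref{eq:F},
\[
Q^N(\alpha_v)\ge F^N(\alpha_v)-n\delta\ge\zeta+\ve-(n+2)\delta\qquad\text{on }B .
\]
On $B$ we also have $Q(\alpha_v)\ge Q^N(\alpha_v)-C/N$ and $\mu(\alpha_v)\ge C^{-1}\omega^n$. Hence $-G_\tau(\alpha_v)\ge C^{-1}\ve\,\omega^n$ on $B$. Combining this with \eqref{eq:small} and \eqref{eq:flux}, and letting $\eta\to0$, we get
\[
C^{-1}\ve\le C\theta+C_\theta\delta .
\]
This is false if we choose first $\theta$ and then $\delta$ small enough. The claim follows.
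\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} \textup{(2)}]
Let $\psi_*$ be as in Proposition \ref{prop:gap}, and put $Z=Z_{\psi_*}$. We first show that there is $\ve_0>0$ such that, at any point of $X\setminus Z$,
\begin{equation}\label{eq:bounded}
\beta\ge\alpha_{\psi_*}-\ve_0\omega\ \text{ and }\ Q(\beta)\ge\zeta-\ve_0\quad\Longrightarrow\quad|\beta|\le1/\ve_0 .
\end{equation}
Otherwise, take counterexamples $\beta_j$ for $\ve_0=1/j$. They are bounded below, so their largest eigenvalues tend to $\infty$. Along a subsequence, the ordered eigenvalue vectors $h(\alpha_{\psi_*})$ at the corresponding points converge to some $a\in\Gamma_k$ with $P(a)\le\zeta-\delta/2$. By monotonicity, $\limsup Q(\beta_j)\le P(a)$, which is a contradiction.

We now use the Alexandrov--Bakelman--Pucci argument of \cite{Blo,Sze}. Let $t$ be so large that $\min Q_t\ge\zeta-\ve_0$. The function $\tilde\varphi_t-\psi_*$ tends to $+\infty$ along $Z$, so it attains its minimum $-M$ at some point outside $Z$. Take a unit coordinate ball centered at this point, from a fixed family of charts. Put
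\[
y=\tilde\varphi_t-\psi_*+\ve_1|x|^2,
\]
where $\ve_1>0$ is fixed so that $\ve_1dd^c|x|^2\le\ve_0\omega$. Let $A$ be the set of points of the ball where $y$ has a supporting affine function of slope less than $\ve_1/2$. Every such slope occurs, so $\int_A\det\nabla^2y\ge C^{-1}$.

On $A$ we have $\nabla^2y\ge0$, and hence $\alpha_t\ge\alpha_{\psi_*}-\ve_0\omega$. By \eqref{eq:bounded} and $\alpha_{\psi_*}\ge-N\omega$, the Laplacian of $y$ is bounded above on $A$. So $\det\nabla^2y\le C$ on $A$, and $A$ has volume at least $C^{-1}$. On $A$ we also have $\tilde\varphi_t\le y\le-M+\ve_1$. Since $\tilde\varphi_t$ is bounded in $L^1$, we obtain $M\le C$. Thus $\tilde\varphi_t\ge\psi_*-C$ for large $t$, and hence for all $t$.

Finally, Lemma \ref{lem:slope} (1) now gives $D_t\le\zeta+(m(t)+C-\psi_*)/t$. By Lemma \ref{lem:slope} (2), $Q_t\to\zeta$ uniformly on compact subsets of $X\setminus Z$.
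\end{proof}

\appendix
\section{Relation to Sz\'ekelyhidi's inequalities}
For an irreducible subvariety $M\subset X$ of codimension $j$ with $1\le j\le\ell$, put
\[
s(M)=\frac{\binom\ell j\int_M\alpha^{\ell-j}\wedge\omega^{n-\ell}}{\binom kj\int_M\alpha^{k-j}\wedge\omega^{n-k}} .
\]
The numerical condition in Sz\'ekelyhidi's conjecture is that $s(M)<1/c$ for all such $M$.

\begin{prop}
We have $s(M)\le\max\supp\nu$. In particular, if $s(M)>1/c$ for some $M$, then $\nu$ is not a Dirac mass and $\zeta<1/c$.
\end{prop}
\begin{proof}
We use the expansion from \cite{LS}. Let $\pi$ be a log resolution of the ideal of $M$, with divisor $E$. Let $\rho$ be a quasi-psh function with analytic singularities given by this ideal \cite[Lemma 2.1]{DP}. Apply Lemma \ref{lem:class} to small multiples of $\rho$. It shows that $\gamma=\pi^*[\alpha]-r[E]$ is a subclass for small $r>0$. We have $\pi_*(-E)^i=0$ for $0<i<j$, and $\pi_*(-E)^j=-[M]$. Therefore
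\[
\tau\deg_k\gamma-\deg_\ell\gamma=V\Bigl(\tau-\frac1c\Bigr)-r^j\bigl(\tau-s(M)\bigr)\binom kj\int_M\alpha^{k-j}\wedge\omega^{n-k}+O(r^{j+1}).
\]
For $\tau=\max\supp\nu$, the left-hand side is at most $W(\tau)=V(\tau-1/c)$. Hence $\tau\ge s(M)$.
\end{proof}

\begin{ex}
Let $X$ be the blow-up of $\mathbb P^3$ at a point, with hyperplane class $H$ and exceptional divisor $E$. Take $(k,\ell)=(2,1)$, $[\omega]=2H-E$ and $[\alpha]=H-pE$. Put $\tau_0=1+\sqrt{7/8}$, and assume that $0<p<1/(2\tau_0)$. We claim that
\[
\nu=\Bigl(2-\frac1{4\tau_0^2}\Bigr)\delta_{\tau_0}+\mathbf 1_{(\tau_0,\,1/(2p))}(s)\,\frac{ds}{2s^3}.
\]
In particular, $\zeta=\tau_0$. No symmetry of $\omega$ or $\alpha$ is assumed.

Let $\tau_0\le\tau\le1/(2p)$. The subclass $H-E/(2\tau)$ gives $W(\tau)\ge2\tau-4+1/(4\tau)$. For the converse, let $\gamma$ be any subclass. Put $q(x,y)=x\cdot y\cdot\pi^*[\omega]$ and $\xi=\gamma-\pi^*[\omega]/(2\tau)$. Then
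\[
\tau\deg_2\gamma-\deg_1\gamma=\tau q(\xi,\xi)-7/(4\tau).
\]
Suppose that this number is positive. Then $q(\xi,\xi)$, $q(\gamma,\gamma)$ and $q(\xi,\gamma)$ are positive, and $q(\gamma,\pi^*[\omega])\ge0$. By the Hodge index theorem, $\xi$ lies in the same component of the positive cone of $q$ as $\pi^*H$. So $0\le q(\xi,\pi^*H)\le2-2/\tau$, and hence $q(\xi,\xi)\le2(1-1/\tau)^2$. This proves that $W(\tau)=2\tau-4+1/(4\tau)$ on the interval. The right-hand side vanishes at $\tau_0$, and its derivative at $1/(2p)$ is $2-p^2=V$. The claim follows from $\nu=W''$.
\end{ex}

\end{document}
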